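# Periodic approximation of aperiodic Schrödinger operators in every dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We characterize the subshifts over $\mathbb Z^d$ whose Schrödinger operators can be approximated in spectrum by periodic operators with matrix-valued potentials. The criterion is that the patterns of each finite size carry strictly positive, locally invariant weights. It holds for every minimal subshift, including those whose matching rules exclude all periodic configurations. The spectral error is $O(1/L)$ for periods of order $L$.

The same construction shows that the crossed product of a totally disconnected $\mathbb Z^d$-system embeds into an AF-algebra if and only if it is stably finite. This extends Pimsner's theorem, for such spaces, from $\mathbb Z$ to $\mathbb Z^d$. Both results hold for all groups of polynomial growth.

## 1 Introduction

Is the spectrum of a quasicrystal a limit of spectra of crystals? Which condition replaces the strong connectedness of de Bruijn graphs beyond dimension one? What can be done if local rules forbid every periodic configuration? This paper answers these questions by allowing the periodic operators to act on vector-valued functions. Only one obstruction then remains, and it is linear.

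### Periodic approximations of subshifts

Throughout, $G$ is a finitely generated group of polynomial growth with finite symmetric generating set $S$ and word length $|\cdot|$. The main case is $G=\mathbb Z^d$. Let $\mathcal A$ be a finite alphabet and $\Xi\subseteq\mathcal A^G$ a subshift.

Beckus [Bec16], in joint work with Bellissard and De Nittis [BBdN18], proved that subshifts converge exactly when the spectra of all their pattern equivariant Schrödinger operators converge. Rates were obtained in [BBC19, BT21]. For $G=\mathbb Z$, a subshift is a limit of periodic orbits if and only if its de Bruijn graphs are strongly connected [Bec16]. In higher dimensions, substitution systems are treated in [Bec16, BBPT24], and the spectral pollution that can arise there is studied in [BBPT26]. The final chapter of [Bec16] asks about the role of the Anderson–Putnam complex and conjectures that cut-and-project sets are periodically approximable.

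With scalar configurations this program cannot succeed in general. No subshift of an aperiodic subshift of finite type [Ber66] is a limit of periodic ones, and some of these subshifts are of cut-and-project type [Lab21]. We therefore enlarge the class of periodic configurations.

**Definition 1.1 (Matrix colouring).** A *matrix colouring* is a family $P=(P_x(b))_{x\in G,\,b\in\mathcal A}$ of orthogonal projections on some $\mathbb C^N$ with $\sum_bP_x(b)=1$ for every $x$. It is *$\Gamma$-periodic*, for a finite index subgroup $\Gamma$, if $P_{\gamma x}=P_x$ for all $\gamma\in\Gamma$.

A *Schrödinger polynomial* is a formally self-adjoint non-commutative polynomial $H$ in symbols $1_b=1_b^*$ $(b\in\mathcal A)$ and $u_g=u_{g^{-1}}^*$ $(g\in G)$. It defines an operator $H^P$ on $\ell^2(G;\mathbb C^N)$ through
$$(1_bf)(x)=P_x(b)f(x),\qquad (u_gf)(x)=f(xg).$$
For $N=1$ a colouring is a point $\xi\in\mathcal A^G$, and one obtains the pattern equivariant Schrödinger operators $H_\xi$. Put $H_\Xi=\bigoplus_{\xi\in\Xi}H_\xi$.

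The basic example is $H=\sum_{s\in S}u_s+\sum_bv(b)1_b$. Here $H^P$ is the usual Laplacian plus a Hermitian matrix potential whose eigenvalues are among the numbers $v(b)$. On $\mathbb Z^d$, Floquet–Bloch theory applies to it whenever $P$ is periodic.

**Definition 1.2 (Incompressible).** Let $\alpha$ be an action of $G$ on a unital AF-algebra $A$. Let $I\subseteq K_0(A)$ be the subgroup generated by the elements $\alpha_g(x)-x$. The action is *incompressible* if $I\cap K_0(A)^+=\{0\}$.

For $A=C(\Xi)$ this says that no finite sum $\sum(\alpha_gh_g-h_g)$ with $h_g\in C(\Xi,\mathbb Z)$ is non-negative and non-zero.

A weight $m$ on the patterns of $\Xi$ with finite support $F\subseteq G$ is a linear functional on the functions that depend only on $F$. It is *locally invariant* if $m(\alpha_sh)=m(h)$ whenever $s\in S$ and $h$ depends only on $F\cap s^{-1}F$. For boxes in $\mathbb Z^d$, such weights are the $d$-cycles of the Anderson–Putnam complex built from these patterns.

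Finally, call a normal subgroup $\Gamma$ of finite index *$L$-sparse* if $|\gamma|>10L$ for all $\gamma\in\Gamma\setminus\{e\}$. An example is $q\mathbb Z^d$ with $q>10L$.

**Theorem A.** *For a subshift $\Xi\subseteq\mathcal A^G$ the following assertions are equivalent.*

1. *$\Xi$ is incompressible.*
2. *For every finite $F\subseteq G$, the $F$-patterns of $\Xi$ carry a strictly positive, locally invariant weight.*
3. *There are periodic matrix colourings $P_n$ such that $\sigma(H^{P_n})\to\sigma(H_\Xi)$ in the Hausdorff metric $d_H$ for every Schrödinger polynomial $H$.*
4. *For every $L\in\mathbb N$ and every $L$-sparse $\Gamma$ there is a $\Gamma$-periodic matrix colouring $P$ such that*
$$d_H\big(\sigma(H^P),\sigma(H_\Xi)\big)\le C_H/L$$
*for every Schrödinger polynomial $H$. The constant depends only on $H$ and $(G,S)$.*

*These assertions hold for every minimal subshift.*

### AF-embeddings of crossed products

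Pimsner [Pim83] proved that $C(X)\rtimes\mathbb Z$ embeds into an AF-algebra if and only if it is stably finite, and gave an equivalent dynamical condition. Brown [Bro98] did the same for actions of $\mathbb Z$ on AF-algebras, where the condition is incompressibility. Voiculescu [Voi93] raised the AF-embedding problem for $\mathbb Z^2$. It is tied to the question of Blackadar and Kirchberg [BK97] whether stably finite nuclear $C^*$-algebras are quasidiagonal.

The higher rank results known to me assume a faithful trace. Matui [Mat02] treated minimal Cantor $\mathbb Z^2$-systems, and Lin [Lin08] treated $\mathbb Z^d$-actions with an invariant measure of full support. The general theorems with a faithful trace are due to Tikuisis, White and Winter [TWW17] and to Schafhauser [Sch20]. Analogues for free groups appear in [KN12, Rai14]. The link between quasidiagonality and the approximation of spectra is discussed in [Bro07].

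Call an action on a unital AF-algebra $A$ *locally finite* if $A$ has a dense invariant subalgebra $A_0$ that is an increasing union of a sequence of finite-dimensional unital $*$-subalgebras. Every action on a totally disconnected compact metrizable space is of this kind, with $A_0$ the locally constant functions.

**Theorem B.** *For a locally finite action of $G$ on a unital AF-algebra $A$ the following assertions are equivalent.*

1. *The action is incompressible.*
2. *$A\rtimes G$ embeds into an AF-algebra.*
3. *$A\rtimes G$ is quasidiagonal.*
4. *$A\rtimes G$ is stably finite.*

For minimal subshifts, assertion 2 of Theorem B is contained in [Lin08, Sch20]. The new points in that case are the Schrödinger form of the approximants, the prescribed period and the rate. In the absence of a faithful trace, Theorem B is, to my knowledge, new already for subshifts over $\mathbb Z^2$.

### Strategy

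The following picture in dimension two motivates the proof but is not used in it. An integer weight prescribes how many copies of each large square patch to take. These copies glue to a closed surface with cone points. The sheets around a cone point carry the same pattern, so a Fourier transform over the sheets turns the cone point into magnetic flux lines. Spreading each flux over a disc of radius $L$ leaves only a field of order $L^{-2}$.

The proof in general has three steps.

- **(1.I)** Incompressibility yields an invariant measure with values in a totally ordered vector space.
- **(1.II)** On a complex of bounded dimension, this measure is realized by the ranks of a vector bundle that is split according to the local pattern. The curvature is bounded independently of the number of patterns and of their weights.
- **(1.III)** The bundle is pulled back to $G$ along a map with Lipschitz constant $O(1/L)$.

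Several ingredients have precedents. Slowly varying unitaries go back to Berg [Ber75]. Total orders on $K_0$ are used for AF-embeddings in [Spi88, Bro98], and periodic covers of bounded multiplicity occur in [SWZ19]. Collecting a sequence of bundles into one bundle over a product algebra is a device of Hanke and Schick [HS06]. Lemma 3.1 is close to the Lipschitz control for $K$-theory in [WXY24].

### Summary

Sections 2, 3 and 4 carry out (1.I), (1.II) and (1.III). Theorems A and B are proved in Section 5. Examples follow in Section 6 and open questions in Section 7.

## 2 Incompressible systems and ordered weights

This section explains the criterion and constructs the ordered measure.

Equip $G$ with the metric $d(x,y)=|x^{-1}y|$ and closed balls $B(x,r)$. By the theorems of Gromov and Bass–Guivarc'h, $G$ is virtually nilpotent, hence amenable and residually finite, and $\#B(x,r)$ is comparable to a fixed power of $r$ for $r\ge1$. If $\Gamma$ is $L$-sparse, normality gives $d(x,\gamma x)>10L$ for $\gamma\ne e$. Constants $C$ depend only on $(G,S)$ unless stated otherwise.

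On a subshift, $\alpha_g(a)(\xi)=a(g^{-1}\xi)$ with $(g\xi)(x)=\xi(g^{-1}x)$. Thus $\alpha_x(1_b)$ is the indicator function of $\{\xi:\xi(x)=b\}$.

**Lemma 2.1.** *Assertions 1 and 2 of Theorem A are equivalent.*

**Proof.** Let $I_F$ be the real span of the functions $\alpha_sh-h$ with $s\in S$ and $h$ depending only on $F\cap s^{-1}F$. By Stiemke's theorem of the alternative, a strictly positive weight annihilates $I_F$ if and only if $I_F$ contains no non-zero, non-negative function. The space $I_F$ is defined over $\mathbb Q$, so it suffices to consider integer-valued $h$. Since $S$ generates $G$, the resulting integer combinations exhaust $I$ as $F$ increases. ∎

**Lemma 2.2.** *If $A\rtimes G$ is stably finite, then the action is incompressible.*

**Proof.** Let $p$ be a projection over $A$ with $[p]\in I$. The action is inner in $A\rtimes G$, so $[p]=0$ in $K_0(A\rtimes G)$. Hence $p\oplus1_r\sim1_r$ for some $r$. Stable finiteness forces $p=0$. ∎

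**Lemma 2.3.** *If the action is incompressible, then there are a totally ordered real vector space $V$ and an invariant homomorphism $z:K_0(A)\to V$ with $z(p)>0$ for every non-zero projection $p\in A$.*

**Proof.** Let $V=(K_0(A)\otimes\mathbb R)/(I\otimes\mathbb R)$ and let $z$ be the natural map. Let $\mathcal C$ be the convex cone of non-empty sums $\sum c_iz(x_i)$ with $c_i>0$ and $0\neq x_i\in K_0(A)^+$.

Suppose $0\in\mathcal C$. Then $\sum c_ix_i=\sum t_jy_j$ for some $y_j\in I$ and $t_j\in\mathbb R$. This is a homogeneous rational linear system in $(c,t)$, so it has an integer solution with all $c_i>0$. As $K_0(A)$ is torsion-free, this gives a non-zero element of $I\cap K_0(A)^+$, a contradiction.

By Zorn's lemma, $\mathcal C$ lies in a maximal convex cone omitting $0$. Such a cone is the set of strictly positive elements of a total order. ∎

If $\Xi$ has an invariant measure of full support, one may take $V=\mathbb R$ and let $z$ be this measure. From now on $V$ and $z$ are fixed.

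**Definition 2.4 (Basis, refinement).** A *basis* is a finite family $w=(w_i)$ of positive elements of $V$ that is linearly independent over $\mathbb Q$. A basis $w'$ *refines* $w$ if $w_i=\sum_ka_{ik}w'_k$ with $a_{ik}\in\mathbb N_0$.

We use the following theorem of Elliott [Ell79]: finitely many positive elements of a totally ordered abelian group are non-negative integer combinations of linearly independent positive elements. Consequently:

- Any two bases have a common refinement.
- Given finitely many $v\in V$, every basis has a refinement in which each $v$ has integer coordinates, and these coordinates are non-negative if $v\ge0$.

Note also that $(w_i/m)$ refines $(w_i)$ for $m\in\mathbb N$.

## 3 Bundles of bounded curvature

This section contains the main construction. It is essential that no constant depends on the ranks of the bundles.

### 3.1 Filling a simplex

Simplices carry their standard Euclidean metric. A *bundle* over a simplicial complex means a Hermitian vector bundle of finite rank with a unitary connection. Both are smooth on each closed simplex and compatible with restriction to faces. Curvatures and connection forms are measured in the operator norm. A *frame* is a unitary trivialization that is smooth on each simplex. It is *$\Lambda$-bounded* if the connection form in this frame has norm at most $\Lambda$.

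Two standard facts are needed.

**(F1)** On a simplex with curvature at most $\Lambda$, parallel transport along the segment from $p$ to $q$ has covariant derivative $O(\Lambda)$ in $p$ and in $q$. Indeed, this derivative is an integral of the curvature along the segment.

**(F2)** For a bundle $E$ with curvature $\Omega$ put $\mathrm{ch}_j(E)=\operatorname{tr}\big((i\Omega/2\pi)^j\big)/j!$. Chern–Weil theory holds in the simplicial setting [Dup76]. On a $2j$-sphere, $j\geq1$, the integral of $\mathrm{ch}_j(E)$ is an integer, and it vanishes exactly when $E$ is stably trivial. On a sphere of odd dimension every bundle is stably trivial.

**Lemma 3.1 (Uniform trivialization).** *For $k\ge2$ and $\Lambda\ge0$ there is $\Lambda_1$ with the following property. If $F$ is a stably trivial bundle over $\partial\Delta^k$ with curvature at most $\Lambda$, then some multiple $F^{\oplus m}$ has a $\Lambda_1$-bounded frame.*

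**Proof.** Otherwise there are such bundles $F_\nu$, of ranks $N_\nu$, for which no multiple has a $\nu$-bounded frame. We first assemble them into one projection, then compute its $K$-class, and finally derive a contradiction.

(i) For each vertex $v$, parallel transport to $v$ gives a frame $\theta_v$ of $F_\nu$ over the star of $v$. It is $O(\Lambda)$-bounded by (F1). Fix smooth functions $\chi_v$, supported in the open stars, with $\sum_v\chi_v^2=1$. Then
$$\iota_\nu=(\chi_v\theta_v)_v:F_\nu\longrightarrow(\mathbb C^{N_\nu})^{k+1}$$
is isometric, and its covariant derivative is bounded uniformly in $\nu$. The projections $e_\nu=\iota_\nu\iota_\nu^*$ are therefore uniformly Lipschitz. They define a projection
$$e=(e_\nu)\in M_{k+1}\big(C(\partial\Delta^k,\mathfrak M)\big),\qquad \mathfrak M=\prod_\nu M_{N_\nu}.$$

(ii) Since $\mathfrak M$ is a von Neumann algebra, $K_1(\mathfrak M)=0$. Projections over $\mathfrak M$ with the same sequence of ranks are equivalent, so $K_0(\mathfrak M)\to\prod_\nu\mathbb Z$ is injective. By Bott periodicity,
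$$K_0\big(C(\partial\Delta^k,\mathfrak M)\big)=K_0(\mathfrak M)\oplus K_{k-1}(\mathfrak M),$$
naturally in $\mathfrak M$. Classes in this group are thus detected by their components. Each $e_\nu$ is stably trivial of rank $N_\nu$, so $[e]=[1]$.

In the monoid of Murray–von Neumann classes this reads $e+r=1+r$ for some integer $r$. Every value $e(t)$ is equivalent to $1_{\mathfrak M}$, so $e$ is full. Hence $m_0e=r+f$ for some $m_0$ and some projection $f$. It follows that $(m_0+1)e=m_0e+1$. Iterating both identities gives
$$(m_0+r)e=m_0e+r=m_0+r.$$

(iii) Put $m=m_0+r$. By (ii), there is a matrix $v$ over $C(\partial\Delta^k,\mathfrak M)$ with $v^*v=1_m$ and $vv^*=e^{\oplus m}$. Approximate $v$ by a finite sum $v_0$ of smooth scalar functions times constant matrices over $\mathfrak M$, and set
$$v_1=e^{\oplus m}v_0\,(v_0^*e^{\oplus m}v_0)^{-1/2}.$$
The component $v_{1,\nu}$ is an isometry onto the range of $e_\nu^{\oplus m}$. It is smooth on each simplex, with derivative bounded uniformly in $\nu$. Hence $v_{1,\nu}^*\iota_\nu^{\oplus m}$ are uniformly bounded frames of $F_\nu^{\oplus m}$. This contradicts the choice of $F_\nu$. ∎

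Let $t_0,\dots,t_k$ be barycentric coordinates. The *core* of $\Delta^k$ is the region where all $t_i\ge1/(2k+2)$.

**Lemma 3.2 (Filling).** *Under the assumptions of Lemma 3.1, some multiple of $F$ extends to a bundle over $\Delta^k$ that is flat on the core and has curvature bounded in terms of $k$ and $\Lambda$.*

**Proof.** Let $\omega$ be the connection form in the frame of Lemma 3.1. Both $\omega$ and $d\omega=\Omega-\omega\wedge\omega$ are bounded in terms of $k$ and $\Lambda$. Choose a smooth $\rho$ with $\rho(0)=1$ and $\rho(t)=0$ for $t\ge1/(2k+2)$.

For $\emptyset\ne J\subsetneq\{0,\dots,k\}$, let $\pi_J$ set the coordinates in $J$ to zero and renormalize the others. Define
$$\tilde\omega=\sum_J(-1)^{\#J+1}\Big(\prod_{i\in J}\rho(t_i)\Big)\,\pi_J^*\omega .$$
On the support of the $J$-term one has $\sum_{i\notin J}t_i\ge1/2$. So $\tilde\omega$ is smooth, and $\tilde\omega$ and $d\tilde\omega$ are bounded in terms of $k$ and $\Lambda$.

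On the face $t_i=0$, the terms $J\not\ni i$ and $J\cup\{i\}$ cancel, and the term whose index set is the complement of $\{i\}$ vanishes. Only $J=\{i\}$ remains. Thus $\tilde\omega$ extends $\omega$. It vanishes on the core. ∎

**Lemma 3.3 (Adjusting the Chern integral).** *For $j,M\in\mathbb N$ there are $b\in\mathbb N$ and $\Lambda_2$ with the following property. Let $F$ be a bundle over $\Delta^{2j}$ that is flat on the core and has rank divisible by $b$. Let $n\in\mathbb Z$ with $|n|\le M\operatorname{rank}F$. Then $F$ can be altered inside the core so that $\int\mathrm{ch}_j(F)$ changes by $n$ and the curvature on the core is at most $\Lambda_2$.*

**Proof.** A generator of $\tilde K^0(S^{2j})$ gives a bundle $\beta$ over $\mathbb R^{2j}$ that is trivial and flat outside a ball and has $\int\mathrm{ch}_j(\beta)=1$. Its mirror image has integral $-1$. Let $b$ be its rank.

Fix $Mb$ disjoint balls in the core. In each ball, up to $\operatorname{rank}F/b$ trivial summands of rank $b$ can be replaced by rescaled copies of $\beta$ or of its mirror image. This produces every required $n$. The curvature bound depends only on $\beta$ and the balls. ∎

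### 3.2 The extension theorem

Let a subgroup $\Gamma\le G$ act simplicially on a complex $Y$, with finitely many orbits of simplices. A *pattern system* assigns to each simplex $\sigma$ a finite-dimensional unital $*$-subalgebra $\mathcal D_\sigma\subseteq A$ such that
$$\mathcal D_\sigma\subseteq\mathcal D_\tau\quad\text{for }\tau\subseteq\sigma,\qquad \mathcal D_{\gamma\sigma}=\alpha_\gamma(\mathcal D_\sigma).$$

**Definition 3.4 (Balanced bundle).** A *balanced bundle* over an invariant subcomplex consists of

- a basis $w=(w_i)$,
- $\Gamma$-equivariant bundles $E_i$, and
- for each simplex $\sigma$, a unital representation $\Phi_\sigma$ of $\mathcal D_\sigma$ by parallel endomorphisms of each $E_i|_\sigma$.

The representations must be compatible with faces and with $\Gamma$. That is, $\Phi_\sigma(a)|_\tau=\Phi_\tau(a)$ for $\tau\subseteq\sigma$, and $\Phi_{\gamma\sigma}(\alpha_\gamma a)=\gamma\Phi_\sigma(a)\gamma^{-1}$. Moreover, for every projection $p\in\mathcal D_\sigma$, the following identities must hold in $V$:

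$$\sum_i\operatorname{rank}\big(\Phi_\sigma(p)E_i\big)\,w_i=z(p),\tag{B1}$$

$$\sum_i\Big(\int_\sigma\mathrm{ch}_j\big(\Phi_\sigma(p)E_i\big)\Big)w_i=0\qquad\text{if }\dim\sigma=2j>0.\tag{B2}$$

Both sides are additive in $p$ and depend only on its equivalence class in $\mathcal D_\sigma$. It therefore suffices to check one minimal projection in each simple summand.

If $w_i=\sum_ka_{ik}w_k'$, the *refined* bundle is $E_k'=\bigoplus_iE_i^{\oplus a_{ik}}$. Refinement preserves the left-hand sides of (B1) and (B2), curvature bounds, flat regions and bounded frames.

**Theorem 3.5 (Extension).** *For $n\in\mathbb N$ and $\Lambda\ge0$ there is $\Lambda'=\Lambda'(n,\Lambda)$ with the following property. Let $\dim Y\le n$. Let $Y_0\subseteq Y$ be an invariant subcomplex, possibly empty, such that all simplices outside $Y_0$ have trivial stabilizer. Then every balanced bundle over $Y_0$ with curvature at most $\Lambda$ has a refinement that extends to a balanced bundle over $Y$ with curvature at most $\Lambda'$.*

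**Proof.** We extend over the $k$-simplices outside $Y_0$ for $k=0,\dots,n$. It suffices to treat one simplex $\sigma$ in each orbit and to translate by $\Gamma$, because $z$ is invariant. There are finitely many orbits, so only finitely many refinements occur. Let $p$ run through one minimal projection in each simple summand $M_{d_p}$ of $\mathcal D_\sigma$.

*Vertices.* Refine so that $z(p)=\sum_ir_{i,p}w_i$ with $r_{i,p}\in\mathbb N_0$. Let $E_i|_\sigma=\bigoplus_p\mathbb C^{d_p}\otimes\mathbb C^{r_{i,p}}$.

*Reduction for $k\ge1$.* The algebra $\mathcal D_\sigma$ lies in the algebras of all faces of $\sigma$. Hence it acts by parallel endomorphisms on $E_i|_{\partial\sigma}$, and
$$E_i|_{\partial\sigma}=\bigoplus_p\mathbb C^{d_p}\otimes F_{i,p}$$
as bundles with connection, where $F_{i,p}$ is the range of $p$. Extending every $F_{i,p}$ over $\sigma$ extends $E_i$ and defines $\Phi_\sigma$. Condition (B1) is inherited from the boundary.

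*Edges.* By (B1) and the independence of the $w_i$, the rank of $F_{i,p}$ is the same at both endpoints. Extend by a trivial bundle.

*Vanishing of the obstruction for $k\ge2$.* If $k=2j+1$, add the identities (B2) over the oriented faces of $\sigma$. This gives
$$\sum_i\Big(\int_{\partial\sigma}\mathrm{ch}_j(F_{i,p})\Big)w_i=0.$$
The coefficients are integers by (F2), so all of them vanish. Thus each $F_{i,p}$ is stably trivial. For even $k$ this is automatic.

Pass to a refinement $(w_i/m)$ and apply Lemma 3.2. It extends each $F_{i,p}$ over $\sigma$, flat on the core, with a curvature bound that depends only on $k$ and the previous bound. For odd $k$ the step is complete.

*Restoring (B2) for $k=2j$.* Put
$$v_p=\sum_i\Big(\int_\sigma\mathrm{ch}_j(F_{i,p})\Big)w_i\in V.$$
The curvature bound gives $|\int_\sigma\mathrm{ch}_j(F_{i,p})|\le M\operatorname{rank}F_{i,p}$, with an integer $M$ depending only on that bound and on $k$. By (B1),
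$$Mz(p)\pm v_p\ge0.$$
Refine so that $v_p=\sum_in_{i,p}w_i$ with integers $n_{i,p}$, and so that $Mz(p)\pm v_p$ have non-negative coordinates. Then $|n_{i,p}|\le M\operatorname{rank}F_{i,p}$.

A further refinement $(w_i/b)$ preserves this inequality and makes all ranks divisible by the number $b$ of Lemma 3.3. That lemma changes $\int_\sigma\mathrm{ch}_j(F_{i,p})$ by $-n_{i,p}$ without affecting $\partial\sigma$. Now (B2) holds on $\sigma$.

At each stage the new curvature bound depends only on $k$ and the previous one. After $n$ stages we obtain $\Lambda'(n,\Lambda)$. ∎

**Remark 3.6.** The correction $v_p$ is bounded by a multiple of $z(p)$, not merely of $z(1)$. For this reason patterns of arbitrarily small, even infinitesimal, weight cause no difficulty. This relative bound takes the place of a faithful trace.

## 4 Periodic models

The bundles are now transported to the group. Assume that the action is locally finite and incompressible. Fix a finite-dimensional unital $*$-subalgebra $\mathcal B\subseteq A_0$, an integer $L\ge1$ and an $L$-sparse subgroup $\Gamma$.

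### 4.1 The nerve at scale $L$

Let $\mathcal V\subseteq G$ be the preimage of a maximal $L$-separated subset of $\Gamma\backslash G$. It is $\Gamma$-invariant and $L$-separated, and every point of $G$ lies within distance $L$ of it. Let $Y$ be the nerve of the cover by the balls $B(v,5L)$, $v\in\mathcal V$.

Comparing volumes of balls shows that $\dim Y\le n$ for some $n=n(G,S)$. The group $\Gamma$ acts on $Y$ with finitely many orbits of simplices. Stabilizers are trivial, since two vertices of a simplex are at distance at most $10L$.

For a simplex $\sigma$ put
$$W_\sigma=\bigcap_{v\in\sigma}B(v,5L),\qquad \mathcal D_\sigma=C^*\big(\alpha_x(\mathcal B):x\in W_\sigma\big).$$
By local finiteness these algebras are finite-dimensional, and they form a pattern system.

Define $y:G\to Y$ by letting the barycentric coordinates of $y(x)$ be proportional to $\max\{0,2L-d(x,v)\}$. These numbers add up to at least $L$, and at most $n+1$ of them are non-zero. Hence $y$ is $\Gamma$-equivariant and has the following property for every $x_0\in G$.

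**(N)** The map $y$ sends $B(x_0,L)$ into the simplex $\sigma(x_0)=\mathcal V\cap B(x_0,3L)$ and is $C/L$-Lipschitz on this ball. Moreover, $B(x_0,L)\subseteq W_{\sigma(x_0)}$.

### 4.2 Existence and comparison

For a basis $w$ with $z(1)=\sum_iN_iw_i$ and $N_i\in\mathbb N_0$, put $D_w=\bigoplus_iM_{N_i}$. A refinement $w'$ induces a unital block-diagonal embedding $D_w\subseteq D_{w'}$.

**Proposition 4.1 (Existence).** *There are a basis $w$ and unital $*$-homomorphisms $\varphi_x:\mathcal B\to D_w$, with $\varphi_{\gamma x}=\varphi_x$ for $\gamma\in\Gamma$, that have the following property. For every $x_0\in G$ there are an injective unital $*$-homomorphism $\psi:\mathcal D_{\sigma(x_0)}\to D_w$ and unitaries $U(x)\in D_w$ such that*
$$\varphi_x(a)=U(x)\,\psi(\alpha_xa)\,U(x)^*,\qquad \|U(x)-U(x')\|\le C\,\frac{d(x,x')}L\tag{4.1}$$
*for all $a\in\mathcal B$ and $x,x'\in B(x_0,L)$.*

**Proof.** Theorem 3.5 with $Y_0=\emptyset$ gives a balanced bundle $(E_i)$ over $Y$ with curvature at most $\Lambda'(n,0)$. Its ranks are the numbers $N_i$.

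Next we find an invariant frame. Form the cone over $Y$ with a $\Gamma$-fixed apex $o$, and use the pattern system $\mathbb C1$ on it. Over $o$ place $\mathbb C^{N_i}$ with the trivial action of $\Gamma$. Together with $(E_i)$ this is a balanced bundle over $Y\sqcup\{o\}$. By Theorem 3.5 it extends over the cone after a refinement. Parallel transport to $o$ yields $\Gamma$-invariant frames $\theta:E_i\to\mathbb C^{N_i}$ over $Y$. They are $C$-bounded by (F1).

Define
$$\varphi_x(a)=\theta_{y(x)}\,\Phi_{\sigma(x)}(\alpha_xa)\,\theta_{y(x)}^{-1},$$
where the endomorphism is evaluated at $y(x)$. Equivariance gives $\varphi_{\gamma x}=\varphi_x$.

Let $x\in B(x_0,L)$. By (N) and compatibility with faces, $\sigma(x)$ may be replaced by $\sigma(x_0)$ in this formula, since both contain the smallest simplex containing $y(x)$. Let $\psi$ be $\Phi_{\sigma(x_0)}$ at the point $y(x_0)$, written in the frame. Let $U(x)$ be parallel transport from $y(x_0)$ to $y(x)$, also written in the frame.

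The first part of (4.1) holds because $\Phi_{\sigma(x_0)}$ is parallel. The second follows from (F1), (N) and the bound on the frame. Finally, $\psi$ is injective by (B1), since $z(p)>0$ for $p\ne0$. ∎

We call a family $(\varphi_x)$ obtained in this way a *model* for $(\mathcal B,L,\Gamma)$. Refining its bundle and frame gives another model, namely its image under $D_w\subseteq D_{w'}$.

**Proposition 4.2 (Comparison).** *Let $\varphi$ and $\varphi'$ be models for $(\mathcal B,L,\Gamma)$ and $(\mathcal B',L',\Gamma')$, where $\mathcal B\subseteq\mathcal B'$, $L\le L'$ and $\Gamma'\subseteq\Gamma$. After passing to a common refinement $w$, there is a $\Gamma'$-periodic family of unitaries $W(x)\in D_w$ with*
$$W(x)\varphi'_x(a)W(x)^*=\varphi_x(a),\qquad \|W(xs)-W(x)\|\le C/L$$
*for all $a\in\mathcal B$, $x\in G$ and $s\in S$.*

**Proof.** Let $Y''$ be the nerve of the disjoint union of the two covers. It has dimension at most $2n+1$ and contains $Y$ and $Y'$ as disjoint subcomplexes. The group $\Gamma'$ acts on it with finitely many orbits and trivial stabilizers.

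For a simplex of $Y''$, take the algebra generated by $\alpha_x(\mathcal B)$, where $x$ runs through the intersection of the corresponding balls. In a common basis, the two given bundles form a balanced bundle over $Y\sqcup Y'$ for this pattern system. Extend it over $Y''$ by Theorem 3.5. The curvature bound again depends only on $(G,S)$.

For $x\in B(x_0,L)$, both $y(x)$ and $y'(x)$ lie in the simplex $\sigma(x_0)\cup\sigma'(x_0)$, whose algebra contains $\alpha_x(\mathcal B)$. Let $W(x)$ be parallel transport along the segment from $y'(x)$ to $y(x)$, written in the frames $\theta'$ and $\theta$. It is $\Gamma'$-periodic and intertwines $\varphi'_x$ with $\varphi_x$ on $\mathcal B$. The estimate follows from (F1), (N) and the bounds on the two frames. ∎

## 5 Convergence of the spectra and AF-embeddings

### 5.1 Proof of Theorem A

The following localization lemma is standard; compare [BBC19, BT21].

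**Lemma 5.1.** *Let $T=\sum_{|g|\le r}T_gu_g$ be self-adjoint on $\ell^2(G;\mathcal H)$, where the $T_g$ are multiplication operators with $\sum\|T_g\|\le M$. For $E\in\sigma(T)$ and $L\ge1$ there is a unit vector $f$, supported in a ball of radius $L/2$, with $\|(T-E)f\|\le C(1+Mr)/L$.*

**Proof.** Put $\chi_v(x)=\max\{0,L/2-d(x,v)\}$ for $v\in G$. The sum $c=\sum_v\chi_v(x)^2$ does not depend on $x$, and $c\ge(L/4)^2\,\#B(e,L/4)$. Also
$$\sum_v|\chi_v(x)-\chi_v(xg)|^2\le2|g|^2\,\#B(e,L/2)\le C\,|g|^2c/L^2.$$
Choose a unit vector $f_0$ with $\|(T-E)f_0\|\le1/L$. Commuting $\chi_v$ with $T$ gives
$$\Big(\sum_v\|(T-E)\chi_vf_0\|^2\Big)^{1/2}\le\sqrt c\;\frac{1+CMr}{L}.$$
Since $\sum_v\|\chi_vf_0\|^2=c$, a normalized $\chi_vf_0$ has the required property for some $v$. ∎

**Proof of Theorem A.** Lemma 2.1 gives (1)⇔(2). The implication (4)⇒(3) holds because $G$ is residually finite. It remains to prove (1)⇒(4) and (3)⇒(1).

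*(1)⇒(4).* Apply Proposition 4.1 with $\mathcal B$ spanned by the functions $1_b$. Set $P_x(b)=\varphi_x(1_b)\in D_w\subseteq M_N$. This is a $\Gamma$-periodic matrix colouring.

Let $r$ bound the total length of the group elements in each monomial of $H$. Enlarging $C_H$, we may assume $L\ge2r$. Fix $x_0$ and let $f$ be supported in $B(x_0,L/2)$. Only sites of $B(x_0,L)$ enter when $H$ is applied to $f$.

On these sites, (4.1) shows that conjugation by $U$ turns $P_x(b)$ into $\psi(\alpha_x1_b)$ and changes each $u_g$ by $O(|g|/L)$. Let $H^\psi$ denote $H$ evaluated on the commuting projections $\psi(\alpha_x1_b)$. Then, for all real $E$,
$$\big|\,\|(H^P-E)Uf\|-\|(H^\psi-E)f\|\,\big|\le C_H\|f\|/L.$$

The joint eigenspaces of these projections are indexed by the patterns of $\Xi$ on $B(x_0,L)$. Every such pattern occurs because $\psi$ is injective. On the corresponding summand, $H^\psi$ acts on $f$ as $H_\xi$ does, for any $\xi\in\Xi$ with that pattern.

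Hence the infima of $\|(H^P-E)f\|$ and of $\|(H_\Xi-E)f\|$, over unit vectors supported in $B(x_0,L/2)$, differ by at most $C_H/L$. Here $H_\Xi$ acts on $\ell^2(G;\ell^2(\Xi))$.

Now let $E$ belong to one of the two spectra. By Lemma 5.1, the corresponding infimum is $O(1/L)$ for some $x_0$. So is the other infimum. By self-adjointness, $E$ is within $O(1/L)$ of the other spectrum.

*(3)⇒(1).* Let $P_n$ be $\Gamma_n$-periodic, and let $\mathfrak B_n$ be the $C^*$-algebra of bounded operators on $\ell^2(G;\mathbb C^{N_n})$ commuting with left translation by $\Gamma_n$. The trace per unit volume is a faithful tracial state on $\mathfrak B_n$. So $\mathfrak B_n$ is stably finite. The quotient $\prod\mathfrak B_n/\bigoplus\mathfrak B_n$ is stably finite as well, since an isometry over it lifts to a sequence that eventually consists of isometries.

For any polynomial $Q$, applying (3) to $Q^*Q$ gives $\|Q^{P_n}\|\to\|Q_\Xi\|$. The operators $Q_\Xi$ are dense in $C(\Xi)\rtimes G$. This algebra therefore embeds unitally into the above quotient, and Lemma 2.2 gives (1).

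Finally, a minimal subshift over an amenable group has an invariant measure of full support. Its pattern frequencies verify (2). ∎

**Remark 5.2.** The proof of (1)⇒(4) is local, and balls of radius $L$ embed into $\Gamma\backslash G$. The same estimate therefore holds for the finite Hermitian matrix defined by $H^P$ on $\ell^2(\Gamma\backslash G;\mathbb C^N)$. These matrices approximate the whole spectrum, without pollution.

### 5.2 Proof of Theorem B

AF-embeddable algebras are quasidiagonal, and quasidiagonal algebras are stably finite. Lemma 2.2 gives (4)⇒(1). So assume (1). We embed $A\rtimes G$ into an algebra of limit-periodic operators and then embed that algebra into an AF-algebra.

*Step 1: a chain of models.* Write $A_0=\bigcup\mathcal B_n$ with increasing finite-dimensional algebras $\mathcal B_n$. Choose decreasing $2^n$-sparse subgroups $\Gamma_n$. Propositions 4.1 and 4.2 give inductively:

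- successive refinements $w^{(n)}$;
- models $\varphi^{(n)}$ for $(\mathcal B_n,2^n,\Gamma_n)$ with values in $D_{w^{(n)}}$;
- $\Gamma_{n+1}$-periodic unitaries $W_n(x)\in D_{w^{(n+1)}}$ comparing $\varphi^{(n+1)}$ with $\varphi^{(n)}$.

Let $D$ be the inductive limit of the algebras $D_{w^{(n)}}$, which is AF, and let $K=\varprojlim G/\Gamma_n$. The periodic functions above are elements of $C(K,D)$. Let $G$ act on $K$ by right translation, and put
$$\mathfrak C=C(K,D)\rtimes G=D\otimes\big(C(K)\rtimes G\big).$$
Its canonical unitaries are again denoted by $u_g$.

*Step 2: a covariant pair.* Put $Z_n=W_1\cdots W_{n-1}$. By Proposition 4.2, the homomorphisms $a\mapsto Z_n\varphi^{(n)}(a)Z_n^*$ on $\mathcal B_n$ extend one another. They are injective by (4.1). Hence they define an injective unital homomorphism $\pi:A\to C(K,D)$.

Proposition 4.2 also gives
$$\|Z_{n+1}u_gZ_{n+1}^*-Z_nu_gZ_n^*\|=\|W_nu_gW_n^*-u_g\|\le C|g|\,2^{-n}.$$
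So $v_g=\lim_nZ_nu_gZ_n^*$ exists and is a unitary representation of $G$. Moreover, $v_gu_g^*\in C(K,D)$.

Let $a\in A_0$ and $g\in G$. For large $n$, both $a$ and $\alpha_ga$ lie in $\mathcal B_n$, and $|g|\le2^n$. Then (4.1), applied with $x_0=x$, yields
$$\|\varphi^{(n)}_{xg}(a)-\varphi^{(n)}_x(\alpha_ga)\|\le C|g|\,2^{-n}\|a\|\qquad(x\in G).$$
Letting $n\to\infty$ gives $v_g\pi(a)v_g^*=\pi(\alpha_ga)$.

*Step 3: injectivity.* Since $G$ is amenable, $(\pi,v)$ defines a homomorphism $A\rtimes G\to\mathfrak C$. Because $v_gu_g^*\in C(K,D)$, it intertwines the canonical conditional expectations onto $A$ and $C(K,D)$. These are faithful and $\pi$ is injective. Hence the homomorphism is injective.

*Step 4: embedding $\mathfrak C$.* The algebra $C(K)\rtimes G$ is separable and nuclear, and it satisfies the UCT [Tu99]. Haar measure gives it a faithful trace, which is amenable by nuclearity. Schafhauser [Sch20] proved that every separable exact $C^*$-algebra with the UCT and a faithful amenable trace embeds into an AF-algebra. Tensoring with $D$ shows that $\mathfrak C$ embeds into an AF-algebra. ∎

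**Remark 5.3.** For $G=\mathbb Z^d$ one may take $\Gamma_n=2^{n+4}\mathbb Z^d$. Then $C(K)\rtimes G$ is a tensor power of a Bunce–Deddens algebra, and [Pim83] suffices in Step 4.

## 6 Examples

### 6.1 One dimension

For $G=\mathbb Z$ and an interval $F$, a locally invariant weight is a circulation on a de Bruijn graph. A strictly positive circulation exists if and only if every connected component is strongly connected. Theorem A thus reduces to the criterion of [Bec16], applied to each component. The orbit closure of $\dots aaabbb\dots$ violates it. Its operators cannot all be approximated, even by matrix colourings.

### 6.2 Wang tilings and cut-and-project subshifts

Let $\Xi$ be a minimal subshift of an aperiodic subshift of finite type over $\mathbb Z^2$. Each periodic scalar colouring contains one of finitely many forbidden patterns. The sum of their indicator functions is a potential that vanishes on $\Xi$, but has norm at least one on every such colouring. So scalar periodic approximation fails.

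This applies to Labbé's cut-and-project subshift of Jeandel–Rao tilings [Lab21]. In its symbolic form, the conjecture of [Bec16] is therefore false for $N=1$. By Theorem A it holds, with rate $1/L$, for all minimal cut-and-project and substitution subshifts once matrices are allowed.

### 6.3 The order of the error

The rate in Theorem A(4) cannot be improved in general. Let $\Xi$ be the orbit of $\dots abab\dots$ and $H=u_11_au_1^*-1_b$, so that $H_\Xi=0$. Let $P$ have odd period $q$, and suppose that $\|H^P\|<1/q$.

Then $P_{x+1}(a)$ is within $1/q$ of $P_x(b)$. Taking complements, the same holds with $a$ and $b$ interchanged. After $q$ steps this gives $\|P_x(a)-P_x(b)\|<1$, which is impossible. Hence the spectral error is at least $1/q$.

### 6.4 Higher-rank graphs

For cofinal $k$-graphs, Clark, an Huef and Sims [CHS16] showed that stable finiteness and quasidiagonality are equivalent. Theorem B removes cofinality.

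**Corollary 6.1.** *The $C^*$-algebra of a row-finite $k$-graph without sources is AF-embeddable if and only if it is stably finite.*

**Proof.** By [KP00] and Takai duality, the algebra is stably isomorphic to $A\rtimes\mathbb Z^k$, where $A$ is the AF-algebra of the skew product graph. The span of the elements $s_\lambda s_\mu^*$ is a dense invariant subalgebra of $A$ and an increasing union of finite-dimensional algebras.

Assume stable finiteness. The argument of Lemma 2.2 gives $I\cap K_0(A)^+=\{0\}$. Adjoining a unit does not change $I$, and a projection over the unitization whose class lies in $K_0(A)$ is a projection over $A$. So Theorem B applies to the unitization. The converse holds for every $C^*$-algebra. ∎

## 7 Discussion

The construction controls the period and the spectral error, but not the size $N$ of the matrices. The constant of Lemma 3.1 is obtained by contradiction, so $C_H$ is not explicit either.

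**Question 1.** Can $N$ be chosen polynomial in $L$ for primitive substitutions and for cut-and-project subshifts with algebraic data?

Total disconnectedness provides finite-dimensional algebras that are nested exactly. Without it, the homology of the space may produce further obstructions. Voiculescu's problem for general compact spaces is not settled here.

**Question 2.** Is every stably finite crossed product $C(X)\rtimes\mathbb Z^d$, with $X$ compact and metrizable, AF-embeddable?

In the proof of Theorem B, polynomial growth supplies amenability, residual finiteness and the bound on the dimension of the nerves. The constant in Theorem 3.5 depends on that dimension.

**Question 3.** Does Theorem B hold for all amenable groups?

## References

[BBC19] S. Beckus, J. Bellissard, H. Cornean, Hölder continuity of the spectra for aperiodic Hamiltonians, *Ann. Henri Poincaré* 20 (2019).

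[BBdN18] S. Beckus, J. Bellissard, G. De Nittis, Spectral continuity for aperiodic quantum systems I. General theory, *J. Funct. Anal.* 275 (2018).

[BBPT24] R. Band, S. Beckus, F. Pogorzelski, L. Tenenbaum, Spectral approximation for substitution systems, *J. Anal. Math.*, to appear.

[BBPT26] R. Band, S. Beckus, F. Pogorzelski, L. Tenenbaum, Spectral pollution in substitution systems, arXiv:2604.12637.

[Bec16] S. Beckus, *Spectral approximation of aperiodic Schrödinger operators*, PhD thesis, Jena, 2016, arXiv:1610.05894.

[Ber66] R. Berger, The undecidability of the domino problem, *Mem. Amer. Math. Soc.* 66 (1966).

[Ber75] I. D. Berg, On approximation of normal operators by weighted shifts, *Michigan Math. J.* 21 (1975).

[BK97] B. Blackadar, E. Kirchberg, Generalized inductive limits of finite-dimensional $C^*$-algebras, *Math. Ann.* 307 (1997).

[Bro98] N. P. Brown, AF embeddability of crossed products of AF algebras by the integers, *J. Funct. Anal.* 160 (1998).

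[Bro07] N. P. Brown, Quasi-diagonality and the finite section method, *Math. Comp.* 76 (2007).

[BT21] S. Beckus, A. Takase, Spectral estimates of dynamically-defined and amenable operator families, preprint, 2021.

[CHS16] L. O. Clark, A. an Huef, A. Sims, AF-embeddability of 2-graph algebras and quasidiagonality of $k$-graph algebras, *J. Funct. Anal.* 271 (2016).

[Dup76] J. L. Dupont, Simplicial de Rham cohomology and characteristic classes of flat bundles, *Topology* 15 (1976).

[Ell79] G. A. Elliott, On totally ordered groups, and $K_0$, in *Ring Theory, Waterloo 1978*, Lecture Notes in Math. 734, 1979.

[HS06] B. Hanke, T. Schick, Enlargeability and index theory, *J. Differential Geom.* 74 (2006).

[KN12] D. Kerr, P. W. Nowak, Residually finite actions and crossed products, *Ergodic Theory Dynam. Systems* 32 (2012).

[KP00] A. Kumjian, D. Pask, Higher rank graph $C^*$-algebras, *New York J. Math.* 6 (2000).

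[Lab21] S. Labbé, Markov partitions for toral $\mathbb Z^2$-rotations featuring Jeandel–Rao Wang shift and model sets, *Ann. H. Lebesgue* 4 (2021).

[Lin08] H. Lin, AF-embeddings of the crossed products of AH-algebras by finitely generated abelian groups, *Int. Math. Res. Pap.* (2008).

[Mat02] H. Matui, AF embeddability of crossed products of AT algebras by the integers and its application, *J. Funct. Anal.* 192 (2002).

[Pim83] M. V. Pimsner, Embedding some transformation group $C^*$-algebras into AF-algebras, *Ergodic Theory Dynam. Systems* 3 (1983).

[Rai14] T. Rainone, MF actions and $K$-theoretic dynamics, *J. Funct. Anal.* 267 (2014).

[Sch20] C. Schafhauser, Subalgebras of simple AF-algebras, *Ann. of Math.* 192 (2020).

[Spi88] J. S. Spielberg, Embedding $C^*$-algebra extensions into AF algebras, *J. Funct. Anal.* 81 (1988).

[SWZ19] G. Szabó, J. Wu, J. Zacharias, Rokhlin dimension for actions of residually finite groups, *Ergodic Theory Dynam. Systems* 39 (2019).

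[Tu99] J.-L. Tu, La conjecture de Baum–Connes pour les feuilletages moyennables, *K-Theory* 17 (1999).

[TWW17] A. Tikuisis, S. White, W. Winter, Quasidiagonality of nuclear $C^*$-algebras, *Ann. of Math.* 185 (2017).

[Voi93] D. Voiculescu, Around quasidiagonal operators, *Integral Equations Operator Theory* 17 (1993).

[WXY24] J. Wang, Z. Xie, G. Yu, Decay of scalar curvature on uniformly contractible manifolds with finite asymptotic dimension, *Comm. Pure Appl. Math.* 77 (2024).
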